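# Pseudoline Arrangements Maximize the Entropy per Crossing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that one constant $\sigma$ governs the enumeration of many kinds of curve arrangements. The number $B_n$ of simple arrangements of $n$ pseudolines is $2^{(\sigma+o(1))\binom n2}$, and no system of pseudochords or pseudosegments with many crossings per curve has more than $\sigma+o(1)$ bits of freedom per crossing. It follows that there are $B_n^{2+o(1)}$ arrangements of $n$ pseudocircles and $2^{(\sigma+o(1))\binom n4}$ non-isomorphic simple drawings of $K_n$. We also confirm the prediction of Widom, Destainville, Mosseri and Bailly that the free-boundary and fixed-boundary entropies of rhombus tilings agree in the limit of high symmetry. The proof zooms in on a large family of arrangements until it looks flat, makes it isotropic by a discrete form of Steiner symmetrization, and builds a hemisphere out of the result.

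## 1 Introduction

A simple pseudoline arrangement of order $n$ consists of $n$ unbounded $x$-monotone curves, any two of which cross exactly once, with no triple points. Write $B_n$ for the number of isomorphism classes, the curves being labeled by their order at the far left, and put $b_n=\log B_n$. All logarithms are binary.

Knuth [12] showed that $b_n/n^2$ lies asymptotically between $1/6$ and $0.7925$. After work of Felsner and of Felsner and Valtr [9], the upper bound was lowered to $0.6496$ by Dallant [5]. The lower bound was raised to $0.1887$ in [9], to $0.2083$ by Dumitrescu and Mandal [6], to $0.2604$ by Dallant [4], and to $0.2721$ by Cortés Kühnast, Dallant, Felsner and Scheucher [2].

These lower bounds superpose bundles of parallel lines and reroute them. The richest pattern appears only where all the bundles overlap, so many crossings are spent in poorer regions. We prove that this loss can always be avoided. There is a constant $\sigma$ such that
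$$b_n=(\sigma+o(1))\binom n2,$$
while $n$ pseudochords with arbitrary prescribed endpoints and $X$ crossings can be arranged in at most $2^{(\sigma+\varepsilon)X+O_\varepsilon(n)}$ ways (Theorem 11). In particular, $b_n/n^2$ converges. Section 5 derives the following consequences.

- There are $B_n^{1+o(1)}$ arrangements of $n$ pseudosegments and $B_n^{2+o(1)}$ arrangements of $n$ pseudocircles. For pseudocircles, the order $2^{\Theta(n^2)}$ is due to Felsner and Scheucher [8].
- There are $2^{(\sigma+o(1))\binom n4}$ non-isomorphic simple drawings of $K_n$. The order $2^{\Theta(n^4)}$ is due to Kynčl [13].
- As $k\to\infty$, the entropy per tile of the regular $2k$-gon tends to the best entropy of any region. Widom, Destainville, Mosseri and Bailly [19] argued for this on physical and numerical grounds.
- A random pseudoline arrangement has no frozen region.
- A single one of the counts in [4] already gives $b_n>0.2825n^2$ for large $n$.

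**Related ideas.** The zooming argument of Section 3 follows the pattern of the variational principle of Cohn, Kenyon and Propp [1]. We treat a system of curves as a surface, in which length counts the curves crossed and area counts crossings. This view, and its link with Gromov's filling area problem, was developed by Cossarini [3]; see Ivanov [11] for the continuous setting. Layering two materials is a standard device in homogenization. The step on which the paper turns is that layering a pattern with its mirror image performs a Steiner symmetrization without losing entropy per crossing.

## 2 Pseudochord arrangements and tangles

We use the pseudochord arrangements of [4], together with a larger class of objects that is easier to glue. All curves and paths are taken in general position.

**Definition 1.** A *tangle* $G$ in a closed disc $\Delta$ is a finite family of curves, each closed or with both ends on $\partial\Delta$, whose union with $\partial\Delta$ is connected. Curves may cross themselves and each other any finite number of times. We view $G$ as a plane graph whose vertices are its crossings and endpoints.

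Let $X(G)$ be the number of crossings. For $p,q\in\partial\Delta$, let $d_G(p,q)$ be the least number of times that a path from $p$ to $q$ in $\Delta$ crosses $G$. Tangles with the same endpoints are *isomorphic* if they are related by a homeomorphism that fixes $\partial\Delta$ pointwise.

**Definition 2.** A *pseudochord arrangement* is a tangle of simple arcs, any two of which cross at most once. A *matching* $M$ of order $n$ is a pairing of $2n$ points of $\partial\Delta$. We write $\operatorname{arr}(M)$ for the set of isomorphism classes of pseudochord arrangements that join the points as prescribed. Let $X(M)$ be the number of crossings in each of them, and let $d_M(p,q)$ be the number of pairs that separate $p$ from $q$.

Note that $d_M$ satisfies the triangle inequality, and that $B_n=|\operatorname{arr}(M)|$ when $M$ pairs antipodal points.

**Some basic facts about tangles.** To *smooth* a crossing is to replace it by two disjoint arcs, in either of the two possible ways. A tangle $G$ *carries* a pseudochord arrangement $A$ if $A$ is obtained by smoothing some crossings of $G$ and then deleting all closed curves.

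We need the theorem of Okamura and Seymour [15]. Take pairs of vertices on the outer face of a plane graph, such that adding an edge for each pair would make all degrees even. Suppose that every vertex set has at least as many leaving edges as pairs that it separates. Then the pairs can be joined by edge-disjoint paths.

**Proposition 3.** *If $G$ and $M$ have the same endpoints and $d_G\ge d_M$, then $G$ carries an arrangement of $M$.*

*Proof.* The parity condition is clear. Given a vertex set $S$, consider the boundary in $\Delta$ of a thin neighborhood of the subgraph induced by $S$. It crosses each leaving edge once, and it consists of closed curves and of arcs with ends on $\partial\Delta$. Every pair separated by $S$ is separated by one of these arcs. An arc from $p$ to $q$ crosses at least $d_M(p,q)$ edges, so the cut condition holds.

Among all systems of edge-disjoint trails joining the pairs, choose one with the fewest proper crossings. No trail crosses itself, since we could remove a loop. No two trails cross twice, since exchanging their portions between two crossings would turn both into touchings. Now smooth every vertex at which a trail turns, following that trail. The unused edges form closed curves, which we delete. ∎

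**Proposition 4.** *There are $2^{O(v)}$ tangles with given endpoints and at most $v$ vertices. For $t\ge1$, an arrangement $A$ with at most $v$ vertices is carried by at most $2^{O(t\log(2+v/t))}$ tangles that have at most $X(A)+t$ crossings.*

*Proof.* We add the boundary cycle to every tangle and use a classical encoding (see [18]). Walk around a spanning tree from a fixed boundary corner. Write an opening and a closing parenthesis for the two sides of each tree edge, and an opening and a closing bracket for the two ends of each other edge. This word determines the plane graph, which proves the first claim. Contracting a tree edge or deleting a non-tree edge erases its two symbols.

Fix a spanning tree $T$ of $A$, and let $G$ carry $A$. Replace each smoothed crossing of $G$ by two vertices of degree three joined by a marked edge. The resulting graph $G'$ determines $G$, contains a subdivision of $A$, and has at most $3t$ more edges than $A$.

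Choose one representative edge in each subdivided edge of $A$. The representatives of $T$ and all non-representative edges of the subdivision form a tree, which we extend to a spanning tree of $G'$. The word of $G'$ then arises from that of $A$ by inserting at most $6t$ symbols, some of them marked. The word of $A$ has length at most $4v$, so there are at most $\sum_{j\le 6t}\binom{4v+j}{j}8^j$ possibilities. ∎

**Sewing.** Let $G$ be a tangle with $N$ endpoints in a convex set $\Delta$. Let $H$ be a system of curves that meets $\partial\Delta$ in an even number $N'$ of other points. To *sew $G$ into $H$ with $t$ rings*, we do the following.

1. Surround $\Delta$ with slightly larger homothetic copies $R_1,\dots,R_t$ of $\partial\Delta$, numbered outwards.
2. Prolong the curves of $G$ radially until just outside $R_t$, and join their ends there in consecutive pairs.
3. Cut off the curves of $H$ just inside $R_1$, and join their ends there in consecutive pairs.

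This creates $O(t(N+N'))$ crossings. Consider a path that starts and ends outside $R_t$. A *visit* is a maximal subpath that stays within $R_t$ and meets $R_1$. Between visits the path stays outside $R_1$, where $H$ is intact. A visit from $p$ to $q$ crosses the curves at least
$$d_G(p,q)+2t \tag{1}$$
times, where $p$ and $q$ are identified with their radial projections on $\partial\Delta$.

## 3 Counting pseudochord arrangements of large matchings

By a *body* we mean a compact convex set $K=-K\subset\mathbb R^2$ with nonempty interior. Writing $|K|$ for its area, put
$$\|v\|_K=\max_{a\in K}\langle a,v\rangle,\qquad \alpha(K)=|K|/4 .$$
For $K=\sum_i[-a_i,a_i]$ we have $\|v\|_K=\sum_i|\langle a_i,v\rangle|$ and $\alpha(K)=\sum_{i<j}|\det(a_i,a_j)|$. Thus, in the pattern of lines $\langle a_i,x\rangle\in\mathbb Z$, a segment $v$ crosses about $\|v\|_K$ lines, and there are $\alpha(K)$ crossings per unit area.

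**Definition 5.** Let $P$ be a parallelogram. A *$(K,C,\delta)$-family* in its dilate $LP$ is a set $\mathcal F$ of pairwise non-isomorphic tangles in $LP$, with a common set of at most $CL$ endpoints, each of which satisfies
$$X(G)\le(\alpha(K)+\delta)|LP|\quad\text{and}\quad d_G(p,q)\ge\|p-q\|_K-\delta L\ \text{ for all }p,q .$$
The body $K$ is *$\theta$-rich* if there are $P$ and $C$ such that, for every $\delta>0$, there are arbitrarily large $L$ admitting such a family with
$$\log|\mathcal F|\ge(\theta\alpha(K)-\delta)|LP| .$$
We define $\sigma$ as the supremum of all $\theta$ for which some body is $\theta$-rich.

The square grid shows that $\sigma\ge0$, and Proposition 4 shows that $\sigma$ is finite. Every invertible linear image of a $\theta$-rich body is $\theta$-rich: apply the inverse transpose to the tangles.

**Zooming in.** We first bound $|\operatorname{arr}(M)|$ with a quadratic error term.

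**Proposition 6.** *Let $\theta>\sigma$ and $\varepsilon>0$. Every matching $M$ of sufficiently large order $n$ satisfies $\log|\operatorname{arr}(M)|\le\theta X(M)+\varepsilon n^2$.*

*Proof.* Suppose that there is a sequence of counterexamples with $n\to\infty$.

*Passing to tilings.* Let $k$ be a large constant. Place the endpoints generically on a circle, and extend each chord outside the disc along the line through its endpoints. Add fewer than $k$ lines missing the disc, so that there are $km$ curves. The members of $\operatorname{arr}(M)$ become distinct pseudoline arrangements that agree outside the disc.

Group the curves by slope into $k$ consecutive bundles of size $m$. Smooth all crossings within each bundle, respecting the left-to-right orientation. In a wiring diagram this replaces the curves of a bundle by its levels. Curves of two given bundles always cross in the same direction, so they still cross exactly once. We have smoothed $k\binom m2$ crossings. By Proposition 4, the operation is therefore at most
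$$2^{O(n^2(\log k)/k)}\text{-to-one}. \tag{2}$$
Fix $k$ so that this factor is at most $2^{\varepsilon n^2/2}$. Implicit constants may now depend on $k$.

We use the standard duality with rhombus tilings [7, 16]. Let $e_i$ be the unit vector at angle $i\pi/k$, and let $Z=\sum_{i=1}^k[0,e_i]$. A face lying above exactly $h_i$ curves of bundle $i$, for each $i$, becomes the vertex $\sum_i h_ie_i$ of a tiling of $mZ$. Crossings become tiles.

Extend $h=(h_1,\dots,h_k)$ affinely over each tile. Then $h$ is $O(1)$-Lipschitz, $\sum_i h_i(x)e_i=x$, and the curves can be redrawn as the level sets $h_i\in\mathbb Z+\frac12$. For $i<j$, the function $\det(\nabla h_i,\nabla h_j)$ is the reciprocal of the area on each tile with sides $e_i,e_j$, and vanishes on the other tiles.

The tiles coming from crossings outside the disc are the same in all our tilings. The remaining region $U$ contains at most $X(M)$ tiles. Its boundary lies in a closed polygonal curve $\Gamma$ of length $2n$, which corresponds to the circle.

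*Finding flat squares.* The maps $x\mapsto h(mx)/m$ lie in a compact subset of $C(Z,\mathbb R^k)$. Cover this set by $2^{o(n^2)}$ balls whose radius tends to zero, and keep only the tilings in the most popular ball. After passing to a subsequence, all the remaining maps converge uniformly to a single Lipschitz map $u$. By Rademacher's theorem, $u$ is differentiable almost everywhere.

At a point $x$ of differentiability, put $a_i=\nabla u_i(x)$ and $K_x=\sum_i[-a_i,a_i]$. This is a body, because $\sum_i u_ie_i$ is the identity. Let $\delta>0$, let $Q$ be a sufficiently small axis-parallel square centered at $x$, and let $L$ be the side of $mQ$. (We shift $mQ$ imperceptibly if general position requires it.) For large $n$, the map $h$ is within $\delta L$ on $mQ$ of an affine map with gradients $a_i$.

Let $G$ be the tangle inside $mQ$. It has at most $CL$ endpoints, where $C=C(k)$, and
$$d_G(p,q)\ge\sum_i|h_i(p)-h_i(q)|-k\ge\|p-q\|_{K_x}-O(\delta L).$$
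Green's formula gives
$$0\le\int_{mQ}\det(\nabla h_i,\nabla h_j)=\oint h_i\,dh_j=(\det(a_i,a_j)+O(\delta))L^2 ,$$
and hence $X(G)=(\alpha(K_x)+O(\delta))L^2$.

Now $K_x$ is not $\theta$-rich. So, given $\eta>0$, every small enough square $Q$ centered at $x$ has the following two properties for large $n$:

(a) once the endpoints are fixed, at most $2^{\theta\alpha(K_x)L^2}$ non-isomorphic tangles occur in $mQ$;

(b) each of them has at least $(\alpha(K_x)-\eta)L^2$ crossings.

*Counting.* By Vitali's covering theorem, finitely many disjoint such squares, of side at most $\eta$ and lying in the interior of $Z$, cover all of $Z$ except for area $\eta$. Dilate them by $m$ and discard those that meet $\Gamma$. The discarded squares have total area $O(\eta m^2)$.

The tiles not contained in a remaining square form a connected set of $O(\eta m^2)$ tiles containing the origin. This set can be chosen in $2^{O(\eta m^2)}$ ways, and it fixes the endpoints on every remaining square. Squares outside $U$ involve no further choice. In a square inside $U$, the isomorphism class of the tangle determines the tiles, as one sees by following each curve from an endpoint. By (a) and (b), these squares together offer at most $2^{\theta X(M)+O(\eta m^2)}$ choices. Thus
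$$\log|\operatorname{arr}(M)|\le\theta X(M)+\varepsilon n^2/2+O(\eta n^2)+o(n^2),$$
which is a contradiction for small $\eta$. ∎

**Matchings with few crossings.** A cutting argument makes the error term linear.

**Proposition 7.** *For every $\varepsilon>0$ there is $C$ such that every matching $M$ of order $n$ satisfies $\log|\operatorname{arr}(M)|\le(\sigma+\varepsilon)X(M)+Cn$.*

*Proof.* Write $X=X(M)$. By Proposition 4, $\log|\operatorname{arr}(M)|\le C_0(X+n)$ for an absolute constant $C_0$. Choose $S$ large in terms of $\varepsilon$, then $R$ large in terms of $S$, and put $C=C_0(R+1)$. It suffices to prove, by induction on $n$, that
$$\log|\operatorname{arr}(M)|\le(\sigma+3\varepsilon)X-\varepsilon X^{5/4}n^{-1/2}+Cn .$$
Note that $X^{5/4}n^{-1/2}\le X$. The claim is therefore immediate if $X\le Rn$. Otherwise $n>R$, and Proposition 6 settles the case $X\ge n^2/S$. So assume $Rn<X<n^2/S$, which implies $X>R^2S$.

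Divide the boundary into four arcs, each with $n/2\pm1$ endpoints. In a given arrangement, let $r$ be the least number of crossings made by a path between two opposite arcs. By Menger's theorem and planar duality, each pair of opposite arcs is joined by $r$ edge-disjoint paths of the arrangement. Every path of one family meets every path of the other at a crossing, and a crossing lies on at most two paths of each family. Hence $r\le2\sqrt X$.

Cut along a simple path that attains $r$. We obtain arrangements of two matchings, with $X_1+X_2=X$ crossings and orders $n_1+n_2=n+r$. Each $n_i$ is at most $(3n/2+3+r)/2$, so $n_1^2+n_2^2\le0.8n^2$. The two matchings are determined by the ends of the cut and the partners of the new endpoints, which take $O(\sqrt X\log X)$ bits to specify. By Hölder's inequality,
$$X_1^{5/4}n_1^{-1/2}+X_2^{5/4}n_2^{-1/2}\ge X^{5/4}(n_1^2+n_2^2)^{-1/4}\ge1.05\,X^{5/4}n^{-1/2}.$$
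The induction goes through provided that
$$0.05\,\varepsilon X^{3/4}n^{-1/2}\ge 2C+O(\log X).$$
The left side is at least $0.05\,\varepsilon R^{1/2}X^{1/4}$, which dominates the logarithm when $R$ is large. This quantity is in turn at least $0.05\,\varepsilon RS^{1/4}$, which exceeds $4C$ when $S$ is large. ∎

## 4 The main construction

We now show that the upper bound is attained.

**Gluing.** Rich bodies can be used as building materials.

**Proposition 8.** *Let a compact convex set $\Omega$ be divided into finitely many convex cells $\Omega_j$. Let $K_j$ be $\theta$-rich bodies contained in the disc of radius $\Lambda\ge1$, and put $\mu=\sum_j\alpha(K_j)|\Omega_j|$. Let $D$ be a pseudometric on $\Omega$ such that $D(p,q)\le\|p-q\|_{K_j}$ whenever $p,q\in\Omega_j$.*

*Then for every $\varepsilon>0$ and all large $\lambda$ there are at least $2^{(\theta\mu-\varepsilon)\lambda^2}$ pairwise non-isomorphic tangles $G$ in $\lambda\Omega$ with*
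$$X(G)\le(\mu+\varepsilon)\lambda^2\quad\text{and}\quad d_G(\lambda p,\lambda q)\ge\lambda D(p,q)-2\ \text{ for }p,q\in\partial\Omega .$$
*They have a common set of at most $C\lambda$ endpoints, where $C$ depends only on $\Omega$ and $\Lambda$.*

*Proof.* Let $P_j$ and $C_j$ witness the richness of $K_j$. Take a small $\delta$, and families $\mathcal F_j$ as in Definition 5 with $L_j\ge1/\delta$. Implicit constants below are independent of $\delta$, and $\lambda$ is large in terms of the $L_j$.

Tile the plane by translates of $(L_j+1)P_j$, keep those inside $\lambda\Omega_j$, and shrink each about its center to a translate of $L_jP_j$. Call the results *slots*. They cover all but an $O(\delta)$ fraction of $\lambda\Omega$. Draw a generic grid of horizontal and vertical lines with spacing $1/\Lambda$. Into each slot of $\lambda\Omega_j$, sew an arbitrary member of $\mathcal F_j$ with $\lceil\delta L_j\rceil+2$ rings.

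The part outside the slots is connected to the outer boundary and does not depend on the members chosen. An isomorphism must therefore fix all of its vertices and half-edges, and so it induces an isomorphism in every slot. Hence different choices give non-isomorphic tangles, and we obtain at least $2^{(\theta\mu-O(\delta))\lambda^2}$ of them. Their endpoints are those of the grid.

The slots contain at most $(\mu+O(\delta))\lambda^2$ crossings. Sewing adds $O(\delta L_j^2)$ per slot, and $O(\delta\lambda^2)$ crossings of the grid survive. This gives the bound on $X(G)$.

Finally, put $D_\lambda(p,q)=\lambda D(p/\lambda,q/\lambda)$. By convexity, $D_\lambda(p,q)\le\Lambda|p-q|$. A path between boundary points consists of $r$ visits and $r+1$ other pieces. By (1), a visit from $p$ to $q$ makes at least $\|p-q\|_{K_j}+2\ge D_\lambda(p,q)+2$ crossings. Any other piece crosses all the grid lines that separate its ends $p$ and $q$, so it makes at least $D_\lambda(p,q)-2$ crossings. The triangle inequality finishes the proof. ∎

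**Making the material isotropic.** Write a body as $K=\{(x,y):|x|\le x_0,\ |y-c(x)|\le w(x)\}$. Its *Steiner symmetral* in the horizontal axis is
$$K^*=\{(x,y):|x|\le x_0,\ |y|\le w(x)\}.$$
This is a body of the same area. Symmetrals in other lines through the origin are defined by rotation.

**Proposition 9.** *Every Steiner symmetral of a $\theta$-rich body is $\theta$-rich.*

*Proof.* The mirror image $K'$ of $K$ in the horizontal axis is $\theta$-rich. Divide the unit square into $r$ equal horizontal strips, and assign $K$ and $K'$ to them alternately. Then $\mu=\alpha(K)=\alpha(K^*)$.

Let $z:[0,1]\to[0,1/r]$ be the zigzag function with slope $1$ on the strips of $K$ and slope $-1$ on the others. For $a=(a_1,a_2)\in K^*$, define
$$\varphi_a(p)=\langle a,p\rangle+c(a_1)\,z(p_2).$$
Its gradient is $(a_1,a_2+c(a_1))\in K$ on the strips of $K$, and $(a_1,a_2-c(a_1))\in K'$ on the others. So the pseudometric
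$$D(p,q)=\sup_{a\in K^*}|\varphi_a(p)-\varphi_a(q)|$$
satisfies the hypothesis of Proposition 8. Moreover, $D(p,q)\ge\|p-q\|_{K^*}-\Lambda/r$.

For any $\delta>0$ and large $r$, Proposition 8 thus provides $(K^*,C,\delta)$-families of the required size, with $C$ independent of $r$. ∎

By a classical theorem of Gross [10] (see [17, Section 10.3]), suitable iterated Steiner symmetrals of any convex body converge in the Hausdorff metric to a disc centered at the origin. Let $\mathbb D$ be the closed unit disc. After scaling, we conclude:

> (∗) For all $\theta<\sigma$ and $\varepsilon>0$ there is a $\theta$-rich body $K$ with $\mathbb D\subseteq K\subseteq(1+\varepsilon)\mathbb D$.

**Curved surfaces.** An isotropic material can be bent into any Riemannian shape.

**Theorem 10.** *Let $g$ be a continuous field of positive semidefinite quadratic forms on $\mathbb D$, with path pseudometric $D_g$, and suppose that $\mu=\frac\pi4\operatorname{area}(g)>0$. Let $M_\lambda$ be matchings of order $O(\lambda)$ on $\partial\mathbb D$ such that, as $\lambda\to\infty$,*
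$$d_{M_\lambda}\le\lambda D_g+o(\lambda)\ \text{ uniformly},\qquad X(M_\lambda)=(\mu+o(1))\lambda^2 .$$
*Then $\log|\operatorname{arr}(M_\lambda)|=(\sigma+o(1))X(M_\lambda)$.*

*Proof.* The upper bound is Proposition 7. For the lower bound, write $M=M_\lambda$ and take $\theta$, $\varepsilon$ and $K$ as in (∗).

Divide $\mathbb D$ into small convex cells. On each cell choose a constant positive definite form $g_j\ge g$, so that the total area increases by at most $\varepsilon$. The norm of $g_j$ equals $\|\cdot\|_{T_j\mathbb D}$ for a linear map $T_j$ of determinant $\sqrt{\det g_j}$. Apply Proposition 8 with $K_j=T_jK$ and $D=D_g$, and scale the result back to $\mathbb D$. This gives at least $2^{(\theta\mu-O(\varepsilon))\lambda^2}$ tangles $G$ with
$$X(G)\le(\mu+O(\varepsilon))\lambda^2\quad\text{and}\quad d_G+2t\ge d_M,$$
for some positive integer $t=o(\lambda)$.

Draw radial segments from the endpoints of $M$ to a larger concentric circle, and regard $M$ as a matching on that circle. Sew $G$ into these segments with $t$ rings. This adds $o(\lambda^2)$ crossings, and the resulting tangles $G'$ are again pairwise non-isomorphic.

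We claim that $d_{G'}\ge d_M$. Identify points with their radial projections. By (1), a visit from $p$ to $q$ makes at least $d_M(p,q)$ crossings. A piece from $p$ to $q$ between visits crosses all the radial segments on one of the two arcs from $p$ to $q$. Each separating pair has an endpoint on that arc, so this piece also makes at least $d_M(p,q)$ crossings. The claim follows from the triangle inequality.

By Proposition 3, each $G'$ carries an arrangement of $M$. Since $X(G')-X(M)=O(\varepsilon\lambda^2)$, Proposition 4 shows that each arrangement arises from at most $2^{O(\varepsilon\log(1/\varepsilon))\lambda^2}$ of the tangles. Let $\varepsilon\to0$ and $\theta\to\sigma$. ∎

**Putting everything together.** Let $M$ pair the antipodal points among $2n$ equally spaced points. Let $g$ be the metric of the unit hemisphere in stereographic coordinates, and put $\lambda=n/\pi$. For boundary points at angle $\vartheta\le\pi$ we have $D_g=\vartheta$ and $d_M\le\lambda\vartheta+1$. Also $\mu=\pi^2/2$, so $\mu\lambda^2=n^2/2$ is asymptotic to $X(M)$. Theorem 10 and Proposition 7 now give our main result.

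**Theorem 11.** *There is a constant $\sigma$ such that $b_n=(\sigma+o(1))\binom n2$. Moreover, for every $\varepsilon>0$ there is $C$ such that every matching $M$ of order $n$ satisfies*
$$\log|\operatorname{arr}(M)|\le(\sigma+\varepsilon)X(M)+Cn .$$

## 5 Consequences

**Pseudosegments, pseudocircles and graph drawings.** By a *drawing* we mean a finite set of simple arcs on the sphere, any two of which cross at most once. The arcs may share endpoints and are otherwise in general position. We count drawings up to homeomorphism.

**Theorem 12.** *For every $\varepsilon>0$ there is $C$ such that, for $N\ge2$, the number of drawings with at most $N$ arcs and at most $X$ crossings is at most $2^{(\sigma+\varepsilon)X+CN\log^2N}$.*

*Proof.* We may assume $1\le X\le N^2$. Put $\rho=\lceil\sqrt{X/N}\rceil$, and view a drawing as a plane graph on its endpoints and crossings.

Suppose that a vertex is at graph distance more than $2\rho$ from all endpoints. Following an arc from it for $\rho$ steps, we meet $\rho$ distinct arcs. Following each of those for $\rho$ steps, we find at least $\rho^2/2$ crossings within distance $2\rho$. So a maximal set of such vertices with pairwise distances above $4\rho$ has at most $2X/\rho^2$ members. Add all endpoints to this set and call the result $W$. Every vertex is within distance $4\rho$ of $W$.

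Make the plane graph connected by adding auxiliary edges. It then contains a tree that includes $W$ and has at most $(8\rho+1)|W|$ edges. Outside a thin neighborhood of this tree, the drawing is a pseudochord arrangement of order $O(N+\sqrt{NX})$. Its matching and the part inside the neighborhood can be specified with
$$O\big((N+\sqrt{NX})\log N\big)\le\varepsilon X/2+O_\varepsilon(N\log^2N)$$
bits. Now apply Theorem 11 with $\varepsilon/2$. ∎

Pseudosegments are the arcs of a drawing without shared endpoints. Pseudocircles are simple closed curves, any two of which are disjoint or cross exactly twice. In a simple drawing of a graph, any two edges have at most one common point. Triple crossings are excluded throughout.

**Corollary 13.** *Up to homeomorphism of the sphere, there are*

1. *$B_n^{1+o(1)}$ arrangements of $n$ pseudosegments;*
2. *$B_n^{2+o(1)}$ arrangements of $n$ pseudocircles, whether or not all pairs are required to cross;*
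3. *$2^{(\sigma+o(1))\binom n4}$ simple drawings of $K_n$.*

*Proof.* Forgetting labels and orientations costs only a factor $2^{O(n\log n)}$. The first claim is then immediate from Theorems 11 and 12.

Marcus and Tardos [14] proved that $n$ pseudocircles can be cut into $O(n^{3/2}\log n)$ arcs, any two of which cross at most once. There are at most $2\binom n2$ crossings, so Theorem 12 gives the upper bound in the second claim. For the lower bound, draw one pseudoline arrangement on each hemisphere. The pair can be recovered once the equator and the labels are specified, which takes $O(n\log n)$ bits.

A simple drawing of $K_n$ has at most $\binom n4$ crossings, which gives the upper bound in the third claim. For the lower bound, take the straight-line drawing on a regular $n$-gon. Split each vertex into $n-1$ nearby endpoints without creating crossings. Every arrangement of the resulting matching $M$ gives a simple drawing of $K_n$. With $\lambda=n^2/(2\pi)$, and for boundary points at angle $\vartheta\le\pi$, we have
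$$X(M)=\binom n4\sim\frac{\pi^2}{6}\lambda^2,\qquad d_M=\lambda\Big(\vartheta-\frac{\vartheta^2}{2\pi}\Big)+O(n).$$
In polar coordinates, let $g=(1-r^2)\,dr^2+r^2d\phi^2$. Its area is $2\pi/3$, so $\mu=\pi^2/6$.

Consider a path between the two boundary points, and let $s$ be its smallest radius. By the Cauchy–Schwarz inequality, its length element is at least $s|d\phi|+\sqrt{(1-r^2)(r^2-s^2)}\,|dr|/r$. Its length is therefore at least
$$s\vartheta+2\int_s^1\sqrt{(1-r^2)(r^2-s^2)}\,\frac{dr}r=s\vartheta+\frac\pi2(1-s)^2\ge\vartheta-\frac{\vartheta^2}{2\pi}.$$
So Theorem 10 applies. ∎

**Rhombus tilings.** All tilings here are edge-to-edge and use rhombi of side one. The next statement says that, in the limit of high symmetry, the boundary of a regular polygon costs no entropy, as predicted in [19].

**Corollary 14.** *A simple polygon of perimeter $\ell$ has at most $2^{(\sigma+\varepsilon)X+O_\varepsilon(\ell)}$ tilings with at most $X$ rhombi. For fixed $k\ge2$ and large $m$, the regular $2k$-gon of side $m$, whose tilings have $X=\binom k2m^2$ rhombi, has at least $2^{(\sigma-O((\log k)/k))X}$ tilings.*

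*Proof.* Join the midpoints of opposite sides in every rhombus. Each resulting curve is monotone in the direction normal to the sides it crosses. Two curves always cross with the same sign, and hence at most once. So we obtain a pseudochord arrangement, and it determines the tiling. Curves that cross parallel sides are disjoint, so at most $2^\ell$ matchings occur. Theorem 11 gives the first claim. The second follows from Theorem 11 and (2), applied to pseudoline arrangements of order $km$. ∎

**Random arrangements.** A random lozenge tiling of a hexagon is frozen near the corners. A random pseudoline arrangement, by contrast, is as flexible as possible everywhere.

**Corollary 15.** *Fix $\varepsilon,C>0$. With probability $1-2^{-\Omega(n^2)}$, a uniformly random pseudoline arrangement of order $n$ has the following property. For every disc whose boundary crosses the curves at most $Cn$ times, the induced matching $M$ satisfies $\log|\operatorname{arr}(M)|\ge\sigma X(M)-\varepsilon n^2$.*

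*Proof.* Suppose that some disc violates the inequality. The part outside it, together with the two bounding curves, is a drawing with $O(n)$ arcs and $\binom n2-X(M)$ crossings. The labels and the matching $M$ take $O(n\log n)$ bits to specify. By Theorem 12, there are at most $2^{\sigma\binom n2-\varepsilon n^2+o(n^2)}$ such arrangements. Compare this with Theorem 11. ∎

**An explicit bound.** Take all lines through points of $\mathbb Z^2$ with slopes $0,\infty,\pm\frac13,\pm\frac12,\pm1,\pm2,\pm3$. The number of crossing pairs per unit square is the sum of $|\det(v,w)|$ over the pairs of the twelve primitive direction vectors, namely
$$\tfrac12(2\cdot17+2\cdot24+4\cdot37+4\cdot52)=219 .$$
Dallant [4, region $R_A$] showed by computer that a suitable unit square has more than $1.787\cdot10^{37}>2^{123.74}$ arrangements. An $L\times L$ block of such squares has order $O(L)$, and its squares can be rearranged independently. Theorem 11 gives $\sigma\ge123.74/219>0.565$.

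**Corollary 16.** *For large $n$, we have $B_n>2^{0.2825n^2}$.*

## 6 Discussion

We close with three questions that the argument leaves open.

- We have not determined $\sigma$. Corollary 16 and [5] give $0.565<\sigma<1.3$, and the simulations in [19] suggest $\sigma\approx0.82$. Future searches for lower bounds need only maximize the number of bits per crossing in a single periodic pattern.
- Our construction imitates uniformly distributed great circles. We conjecture that a uniformly random arrangement has this limit shape. The main missing step is a strict form of Proposition 9, showing that only ellipses are $\sigma$-rich.
- Proposition 6 uses compactness and gives no rate of convergence. What is the order of $b_n-\sigma\binom n2$?
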